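\documentclass[reqno,12pt]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\usepackage[utf8]{inputenc}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{coro}[theo]{Corollary}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\theoremstyle{remark}
\newtheorem{Remark}{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Aff}{\mathbb A}
\newcommand{\Ga}{\mathbb G_a}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\Qbar}{\overline{\mathbb Q}}
\newcommand{\EE}{{\bf E}}
\newcommand{\calA}{\mathcal A}
\newcommand{\calF}{\mathcal F}
\newcommand{\calH}{\mathcal H}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Lie}{Lie}

\begin{document}

\title{The ring of values of $E$-functions is a ring of functions}
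\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Fischler and Rivoal have shown that the ring $\EE$ of values of $E$-functions at algebraic points is not a field. We prove that each $\xi\in\EE$ is the value at $1$ of a finite sum $\Psi(\xi)=\sum_r x^rf_r(x)$, with rational $r\ge0$ and $E$-functions $f_r$, chosen so that $\Psi$ is a ring morphism and preserves fields of definition. We deduce which algebraic varieties describe the relations between such values, that a system of equations over $\Q$ solvable in values at $1$ of $E$-functions with rational coefficients has a rational solution, and that $2^i\notin\EE$. We also determine $\EE$ up to isomorphism. For this we show that every simple Lie type occurs in the Galois theory of $E$-functions.
\end{abstract}

\section{Introduction}

An $E$-function is a series $\sum_{n\ge0}a_nx^n/n!\in\Qbar[[x]]$ which is holonomic (it satisfies a non-zero linear differential equation over $\Qbar(x)$) and for which there is $C>0$ such that, for all $n$:
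\begin{itemize}
\item[$(a)$] the conjugates of $a_n$ are bounded by $C^{n+1}$;
\item[$(b)$] the least common denominator of $a_0,\ldots,a_n$ is at most $C^{n+1}$.
\end{itemize}
The series $\sum a_nx^n$ is then a $G$-function. These notions go back to Siegel \cite{siegel}. We fix an embedding $\Qbar\subset\C$. For a subfield $K$ of $\Qbar$, let $\EE_K$ be the ring of numbers $f(1)$, where $f$ is an $E$-function with coefficients in $K$. The ring $\EE=\EE_{\Qbar}$ consists of all values of $E$-functions at algebraic points.

\bigskip

Fischler and Rivoal \cite[Theorem 1.1]{FR} proved that $\EE$ is not a field, that it is neither noetherian nor factorial, and that $e+1$, $J_0(1)$ and certain values ${}_1F_1(a;b;1)$ are not invertible in it. Their tool is a ring morphism $\Phi_\theta$ from $\EE$ to exponential polynomials, such that $\Phi_\theta(\xi)(1)=\xi$. The coefficients of $\Phi_\theta(\xi)$ are complex numbers obtained by summing divergent series, and their non-vanishing has to be checked case by case.

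Their theorem is about the equation $X_1X_2=1$. Here we consider arbitrary systems of algebraic equations. Beukers' theorem \cite{beukers} lifts relations between values to relations between functions, but the coefficients then depend on $x$. For instance $f_1(1)f_2(1)=1$ only gives $f_1f_2=1+(x-1)g$. Our main result removes this dependence for all relations at once, by a coherent choice of the functions. Let $\calF_K$ be the ring of finite sums $\sum_r x^rf_r(x)$, where the $r$ are non-negative rationals and the $f_r$ are $E$-functions with coefficients in $K$. Put $\calF=\calF_{\Qbar}$.

\begin{theo}\label{th1}
There is a morphism of $\Qbar$-algebras $\Psi:\EE\to\calF$ such that:
\begin{itemize}
\item[$(i)$] $\Psi(\xi)(1)=\xi$ for all $\xi\in\EE$;
\item[$(ii)$] $\Psi(\EE_K)\subset\calF_K$ for every subfield $K$ of $\Qbar$;
\item[$(iii)$] every element of $\calF[1/x]$ is, in a unique way, a finite sum $\sum_{r\in\Q}x^r\Psi(\xi_r)$ with $\xi_r\in\EE$.
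\end{itemize}
In particular, for $P\in\Qbar[X_1,\ldots,X_m]$, we have $P(\xi_1,\ldots,\xi_m)=0$ if and only if the function $P(\Psi(\xi_1),\ldots,\Psi(\xi_m))$ is identically zero.
\end{theo}

Thus $\xi\mapsto\Psi(\xi)(0)$ is a morphism of $K$-algebras $\EE_K\to K$: a system of equations over $K$ which is solvable in $\EE_K$ is solvable in $K$. The proof gives more. Call \emph{$K$-locus} of a point of $\C^m$ the smallest closed subvariety of $\Aff^m$ defined over $K$ that contains it.

\begin{theo}\label{th2}
Let $K$ be a subfield of $\Qbar$.
\begin{itemize}
\item[$(i)$] If $\xi\in(\Frac\EE_K)^m$ has $K$-locus $V$, then $\xi$ is a limit of points of $V(K)$.
\item[$(ii)$] The $K$-loci of the points of $(\Frac\EE_K)^m$ are exactly the closed subvarieties of $\Aff^m$ that are unirational over $K$.
\item[$(iii)$] The $\Qbar$-loci of the points of $\EE^m$ are exactly the Zariski closures of the images of $\Qbar$-morphisms $\Gm^d\to\Aff^m$, $d\ge0$.
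\end{itemize}
\end{theo}

For example, $7$ is not a sum of three squares in $\Frac\EE_\Q$. Conjecture 1.2 of \cite{FR} on units is also an immediate consequence of Theorem~\ref{th1}, and we can exclude from $\EE$ some classical constants that are not built from $E$-functions.

\begin{coro}\label{cor}
\begin{itemize}
\item[$(i)$] The units of $\EE$ are the numbers $\alpha e^\beta$ with $\alpha\in\Qbar^\times$, $\beta\in\Qbar$.
\item[$(ii)$] Let $a\in\Qbar^\times$, $b\in\Qbar\setminus\Q$ and $a^b=e^{b\log a}$ with $\log a\ne0$. If $|a^b|=1$ then $a^b\notin\EE$. In particular $2^i\notin\EE$ and $e^{i\pi\sqrt2}\notin\EE$.
\item[$(iii)$] If $\wp$ is a Weierstrass elliptic function with real algebraic invariants, then $\wp(1)+i\wp'(1)\notin\Frac\EE$.
\end{itemize}
\end{coro}

Our last result identifies the abstract ring $\EE$, with no factor left undetermined. Let $\EE_{\exp}$ be the ring of finite sums $\sum\alpha_ke^{\beta_k}$ with $\alpha_k,\beta_k\in\Qbar$. Let $\mathcal S$ be the list of all simply connected almost simple groups over $\Qbar$, up to isomorphism: special linear, symplectic and spin groups, and $G_2,F_4,E_6,E_7,E_8$. We write $\Qbar[S]$ for the coordinate ring of $S$.

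\begin{theo}\label{th3}
There is an isomorphism of $\EE_{\exp}$-algebras
$$\EE\;\simeq\;\EE_{\exp}[X_1,X_2,\ldots]\otimes\bigotimes_{S\in\mathcal S}\bigotimes_{n\ge1}\Qbar[S],$$
where the tensor products are taken over $\Qbar$.
\end{theo}

In particular $\EE$ retracts onto $\EE_{\exp}$. Hence a polynomial system over $\EE_{\exp}$ which is solvable in $\EE$ is solvable in $\EE_{\exp}$. The case of one linear equation in one unknown is \cite[Corollary 3.2]{FR}.

\bigskip

We use differential Galois theory in place of asymptotic expansions. The idea of viewing an algebra of values as the fibre of a family with a group action is due to Andr\'e \cite{andresol}, and the tannakian category behind $E$-functions is studied by Fres\'an and Jossen \cite{FJ}. The decomposition $\EE=\Qbar\otimes\EE_\Q$ is proved in \cite{liouville}, and the choice of a good $E$-function with prescribed values is the subject of \cite{sing}. The point of our proof of Theorem~\ref{th1} is that setting $\log x=0$ in a Picard--Vessiot ring gives a torsor, which extends to the affine line and is therefore trivial over $\Q$. Theorem~\ref{th3} needs two further arithmetic results, Theorem~\ref{thsimple} and Lemma~\ref{lemiso}.

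\bigskip

The torsors are constructed in \S\ref{sec2}. In \S\ref{sec3} we trivialize them and prove Theorems~\ref{th1} and~\ref{th2} and Corollary~\ref{cor}. Explicit systems of $E$-functions with simple Galois groups are given in \S\ref{sec4}. Theorem~\ref{th3} is proved in \S\ref{sec5}, and \S\ref{sec6} lists what we could not settle.

\section{$E$-operators and torsors}\label{sec2}

We view $\calA_K=\calF_K[1/x]$ as a ring of Puiseux series, and put $\calA=\calA_{\Qbar}$. The coefficients of an $E$-function lie in a number field and its Galois conjugates are $E$-functions, so $\calA_K=K\otimes_\Q\calA_\Q$. An $E$-function vanishing at $0$ is $x$ times an $E$-function, so an element of $\calA_K$ without negative exponents lies in $\calF_K$. Let $\ell$ be an indeterminate standing for $\log x$, and extend $\theta=x\frac d{dx}$ by $\theta\ell=1$. The field of constants of $\Frac\calA[\ell]$ is $\Qbar$.

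We need the following results of Andr\'e \cite[Th\'eor\`emes 4.2 and 4.3]{andre} and Beukers \cite[Proposition 4.1]{beukers}.

\begin{theo}\label{thAB}
Let $f$ be an $E$-function.
\begin{itemize}
\item[$(i)$] $f$ is annihilated by a monic operator $L\in\Qbar[x^{\pm1}][\frac d{dx}]$ which has a basis of solutions in $\calA[\ell]$ and slopes at most $1$ at infinity.
\item[$(ii)$] If $f(1)=0$, then $f(x)/(x-1)$ is an $E$-function.
\end{itemize}
\end{theo}

Here $L$ is an $E$-operator divided by its leading coefficient. Its wronskian has the form $cx^re^{\beta x}$, so it is a unit of $\calA$.

Enumerate the $E$-functions as $f_1,f_2,\ldots$ and choose such operators $L_1,L_2,\ldots$. Consider the direct sum of the companion systems of $\theta^2$, of $L_1,\ldots,L_j$ and of their Galois conjugates. It has a fundamental matrix which is invertible over $\calA[\ell]$. Its entries lie in $\Qbar((t_j))[\ell]$, where $t_j=x^{1/n_j}$, and we may assume $j\mid n_j$ and $n_j\mid n_{j+1}$. Put $R_j=\Q[t_j^{\pm1}]$ and $\overline R_j=\Qbar[t_j^{\pm1}]$. Let $P_j\subset\calA[\ell]$ be the $\overline R_j$-algebra generated by the entries of this matrix and of its inverse.

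There are no new constants, so $P_j$ is a Picard--Vessiot ring over the simple differential ring $\overline R_j$. By \cite[\S\S1.3 and 2.4]{andresol}, the group $G_j$ of differential $\overline R_j$-automorphisms of $P_j$ is the differential Galois group of the system over $\Qbar(t_j)$, and $\Spec P_j$ is a right $G_j$-torsor over $\overline R_j$. Let $H_j$ be the stabilizer of $\ell$ in $G_j$, and let $B_j=P_j\cap\calA_\Q$. The rings $B_j$ increase and their union is $\calA_\Q$.

\begin{prop}\label{proptors}
\begin{itemize}
\item[$(i)$] $G_j=H_j\rtimes\Ga$, where $c\in\Ga$ acts by $\ell\mapsto\ell+c$. The groups $G_j$ and $H_j$ are connected.
\item[$(ii)$] Restriction gives a surjective morphism $H_{j+1}\to H_j$.
\item[$(iii)$] These groups and morphisms are defined over $\Q$. The scheme $X_j=\Spec B_j$ is a right $H_j$-torsor over $R_j$, and the maps $X_{j+1}\to X_j$ are equivariant.
\end{itemize}
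\end{prop}

\begin{proof}
$(i)$ The quotient $(\Spec P_j)/G_j^0$ is a connected finite \'etale cover of $\Spec\overline R_j$, of degree $d=[G_j:G_j^0]$. It is therefore obtained by adjoining a $d$-th root of $t_j$. Since $P_j\subset\Qbar((t_j))[\ell]$, we have $d=1$. The substitutions $\ell\mapsto\ell+c$ commute with $\theta$, so they preserve $P_j$. They give a section of the morphism $G_j\to\Ga$, $g\mapsto g(\ell)-\ell$, whose kernel is $H_j$. This proves $(i)$.

$(ii)$ The powers $t_{j+1}^k$ with $0\le k<n_{j+1}/n_j$ are linearly independent over $\Qbar((t_j))[\ell]$. So $\overline R_{j+1}\otimes_{\overline R_j}P_j$ is a Picard--Vessiot subring of $P_{j+1}$ on which $G_j$ acts. By Galois theory each $g\in G_j$ extends to an element of $G_{j+1}$. If $g$ fixes $\ell$, so does its extension.

$(iii)$ Being stable under all $\ell\mapsto\ell+c$, the ring $P_j$ is stable under $\partial/\partial\ell$. It contains $\ell$, so $P_j=(P_j\cap\calA)[\ell]$. It is also stable under the action of ${\rm Gal}(\Qbar/\Q)$ on coefficients, so $P_j=\Qbar\otimes_\Q B_j[\ell]$. The Hopf algebra $\Qbar[G_j]$ is the ring of constants of $P_j\otimes_{\overline R_j}P_j$, and the coaction is $f\mapsto1\otimes f$. Hence $G_j$, its action and the restriction maps descend to $\Q$. So does $G_j\to\Ga$, which is given by $1\otimes\ell-\ell\otimes1$. Finally $X_j$ is the zero fibre of the equivariant map $\ell:\Spec B_j[\ell]\to\Aff^1_{R_j}$, so it is a torsor under the kernel $H_j$.
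\end{proof}

\section{A section of the evaluation map}\label{sec3}

We shall trivialize the torsors $X_j$ compatibly, without creating poles at $0$. By a theorem of Raghunathan and Ramanathan \cite{RR} (see also \cite{gille}), over a field of characteristic zero, every torsor on the affine line under a connected reductive group comes from the base field.

\begin{lem}\label{lemtriv}
Let $N$ be a linear algebraic group over $\Q$, let $Z$ be a right $N$-torsor over $\Q[t^{\pm1}]$, and let $z\in Z(\Q((t)))$. Then $z=s\nu$ with $s\in Z(\Q[t^{\pm1}])$, $\nu\in N(\Q[[t]])$ and $\nu(0)=1$.
\end{lem}

\begin{proof}
Use $z$ to glue $Z$ to the trivial torsor over $\Q[[t]]$, as in \cite{BL}. This extends $Z$ to a torsor $\overline Z$ over $\Q[t]$ with $z\in\overline Z(\Q[[t]])$. In particular $\overline Z$ has a rational point above $t=0$.

We claim that $\overline Z$ is trivial. The finite \'etale cover $\overline Z/N^0$ of $\Aff^1_\Q$ has a section through the image of this point, because $\Aff^1_{\Qbar}$ is simply connected. So we may assume that $N$ is connected. Let $U$ be its unipotent radical. The torsor $\overline Z/U$ comes from $\Q$ and has a rational point, so it has a section. The fibre of $\overline Z$ over this section is a $U$-torsor on an affine scheme, hence trivial. This proves the claim.

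Thus $z=s\nu$ with $s\in\overline Z(\Q[t])$ and $\nu\in N(\Q[[t]])$. Replace $(s,\nu)$ by $(s\nu(0),\nu(0)^{-1}\nu)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th1}]
The inclusion $B_j\subset\Q((t_j))$ is a point $z_j\in X_j(\Q((t_j)))$. We construct factorizations
\begin{equation}\label{eqfact}
z_j=s_jy_j,\qquad s_j\in X_j(R_j),\quad y_j\in H_j(\Q[[t_j]]),\quad y_j(0)=1,
\end{equation}
such that $s_{j+1}$ maps to $s_j$ and $y_{j+1}$ maps to $y_j$. Lemma~\ref{lemtriv} gives the case $j=1$. Assume \eqref{eqfact} holds for $j$. The surjection $H_{j+1}\to H_j$ is smooth, so $y_j$ lifts to some $y\in H_{j+1}(\Q[[t_{j+1}]])$ with $y(0)=1$. The fibre of $X_{j+1}\to X_j\otimes_{R_j}R_{j+1}$ over $s_j$ is a torsor under $\ker(H_{j+1}\to H_j)$, and $z_{j+1}y^{-1}$ is a point of it. Lemma~\ref{lemtriv} gives $z_{j+1}y^{-1}=s_{j+1}\nu$, and we put $y_{j+1}=\nu y$.

The section $s_j$ trivializes $X_j$. By \eqref{eqfact}, this means that
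$$R_j\otimes\Q[H_j]\longrightarrow B_j,\qquad a\otimes\varphi\longmapsto a\,\varphi(y_j)$$
is an isomorphism. The series $\varphi(y_j)$ lie in $\calA_\Q$ and have no negative exponents, so they lie in $\calF_\Q$. Let $\calH_K\subset\calF_K$ be the increasing union of the rings $\{\varphi(y_j):\varphi\in K[H_j]\}$. Passing to the limit and extending scalars, we get
\begin{equation}\label{eqsum}
\calA_K=\bigoplus_{r\in\Q}x^r\calH_K.
\end{equation}
In particular, evaluation at $1$ maps $\calH_K$ onto $\EE_K$.

Let us show that it is injective. By \eqref{eqsum} there is a ring morphism $\eps:\calA\to\calH_{\Qbar}$ which is the identity on $\calH_{\Qbar}$ and sends every $x^r$ to $1$. Let $F\in\calH_{\Qbar}$ vanish at $1$, and write $F=\sum x^rf_r$ with $E$-functions $f_r$. By Theorem~\ref{thAB}$(ii)$, $\sum f_r=(x-1)g$ for some $E$-function $g$. Hence
$$F=\eps(F)=\eps\Big(\sum f_r\Big)=\eps(x-1)\,\eps(g)=0.$$
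Let $\Psi$ be the inverse of the evaluation map $\calH_{\Qbar}\to\EE$. Then $(i)$ and $(ii)$ hold, and $(iii)$ is \eqref{eqsum}.
\end{proof}

For later use, put $\eta_j=y_j(1)\in H_j(\R)$. We have shown that $\varphi\mapsto\varphi(\eta_j)$ induces an isomorphism
\begin{equation}\label{eqiso}
\varinjlim K[H_j]\;\simeq\;\EE_K.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{th2}]
Let $\xi\in(\Frac\EE_K)^m$ have $K$-locus $V$. By \eqref{eqiso}, for some $j$ there is a dominant rational map $\varphi$ from $H_j$ to $V$, defined over $K$ and regular at $\eta_j$, such that $\xi=\varphi(\eta_j)$. The connected group $H_j$ is unirational over $\Q$ \cite[Theorem 18.2]{borel}, so $V$ is unirational over $K$.

A dominant rational map over $\Q$ from an affine space to $H_j$ is smooth at some rational point. So the closure of $H_j(\Q)$ in $H_j(\R)$ is a subgroup with non-empty interior, and it contains the identity component of $H_j(\R)$. This component contains $\eta_j$, because $y_j$ restricted to $[0,1]$ is a path from $1$ to $\eta_j$. Applying $\varphi$ gives $(i)$.

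By the Lindemann--Weierstrass theorem $\EE$ has infinite transcendence degree, and so does $\EE_\Q$. Evaluating a parametrization of a unirational variety at algebraically independent elements of $\EE_\Q$ completes the proof of $(ii)$.

If $\xi\in\EE^m$, then $\varphi$ is a morphism. Over $\Qbar$, the Levi decomposition and the big Bruhat cell show that $H_j$ has a dense open subset isomorphic to $\Gm^d$. Conversely, given a morphism $\Gm^d\to\Aff^m$, evaluate it at $(e^{\beta_1},\ldots,e^{\beta_d})$, where the $\beta_k\in\Qbar$ are linearly independent over $\Q$. This proves $(iii)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
$(i)$ Let $\xi$ be a unit. For a suitable $n$, the function $\Psi(\xi)(t^n)$ and its inverse $\Psi(1/\xi)(t^n)$ are entire of finite order, with algebraic Taylor coefficients. By Hadamard's theorem $\Psi(\xi)(t^n)=\alpha e^{Q(t)}$, with $\alpha=\Psi(\xi)(0)$ and $Q\in t\Qbar[t]$. So $\xi=\alpha e^{Q(1)}$. The converse is clear.

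$(ii)$ The ring $\EE$ is stable under complex conjugation, so its elements of modulus $1$ are units. If $a^b=\alpha e^\beta$, then $\beta=b\log a-\log\alpha$ for some determination of $\log\alpha$. Baker's theorem \cite{baker} forces $\beta=0$. Then $a^b$ is algebraic, contrary to the Gelfond--Schneider theorem.

$(iii)$ Otherwise, by conjugation, both $\wp(1)$ and $\wp'(1)$ would lie in $\Frac\EE$. By Schneider's theorem \cite{baker}, $\wp(1)$ is transcendental. So the $\Qbar$-locus of $(\wp(1),\wp'(1))$ is a curve of genus $1$, contrary to Theorem~\ref{th2}$(ii)$.
\end{proof}

\begin{Remark}
This recovers \cite[Theorem 1.1]{FR}. No number $e^{1/2^n}+1$ is a unit. As in \cite{FR}, the ideals $(e^{1/2^n}-1)$ therefore increase strictly, which is impossible in a noetherian or factorial ring. Next, let $f$ be $J_0$, or ${}_1F_1(a;b;x)$ with $a,b-a\in\Q\setminus\Z$. Then $f$ satisfies an irreducible equation of order $2$, so $f$, $f'$ and $e^{\beta x}$ are linearly independent over $\Qbar(x)$. By \cite[Corollary 1.4]{beukers}, $f(1)$ is not of the form $\alpha e^\beta$.
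\end{Remark}

\section{Explicit systems with simple Galois group}\label{sec4}

\subsection{The systems}

Let $\mathfrak g$ be a split simple Lie algebra over $\Q$, of dimension $N$ and Coxeter number $h$. We denote by $\mathfrak t$ a split Cartan subalgebra, by $\Delta$ the root system and by $Q^\vee\subset\mathfrak t$ the coroot lattice. Let $\alpha_1,\ldots,\alpha_r$ be the simple roots and $\alpha_0$ the lowest root. For $0\le j\le r$, let $(e_j,\alpha_j^\vee,f_j)$ be the corresponding $\mathfrak{sl}_2$-triple, with $e_j$ and $f_j$ taken from a Chevalley basis. Define $\rho^\vee\in\mathfrak t$ by $\alpha_j(\rho^\vee)=1$ for $j\ge1$, so that $\alpha_0(\rho^\vee)=1-h$.

Using the adjoint representation in this basis, we view $\mathfrak g$ inside $M_N$ and the adjoint group $S$ inside ${\rm GL}_N$. The integer matrix $\Lambda=e_0+\cdots+e_r$ is semisimple \cite{kostant}. For $\lambda\in\mathfrak t$ consider the system
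\begin{equation}\label{eqsys}
\theta Y=(\lambda+x\Lambda)Y.
\end{equation}
Call $\lambda$ \emph{generic} if the rational numbers $\alpha(\lambda)$, $\alpha\in\Delta\cup\{0\}$, are pairwise distinct modulo $\Z$. In that case \eqref{eqsys} has a unique solution $F_\lambda(x)x^\lambda$ with $F_\lambda\in{\rm GL}_N(\Q[[x]])$ and $F_\lambda(0)=1$. Since $k-{\rm ad}\,\lambda$ is invertible on $\mathfrak g$ for $k\ge1$, the matrix $F_\lambda$ can be built as a product of factors $\exp(x^kX_k)$ with $X_k\in\mathfrak g$. So $F_\lambda\in S(\Q[[x]])$.

\begin{theo}\label{thsimple}
If $\lambda$ is generic, the entries of $F_\lambda$ are $E$-functions, and the differential Galois group of \eqref{eqsys} over $\Qbar(x)$ is $S$.
\end{theo}

The systems \eqref{eqsys} are pull-backs of deformations of the Frenkel--Gross connection \cite{FG}; related geometric constructions are in \cite{HNY,LT}. Kamgarpour and Sage \cite{KS} compute the Galois groups of these deformations when the monodromy group is connected, and the argument with degrees of invariants in \S\ref{sec43} follows \cite{FG,KS}. The classical types and $G_2$ are also provided by Katz's hypergeometric equations \cite{katz}.

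\subsection{The solutions are $E$-functions}

We first treat integral parameters and then interpolate $p$-adically, in the spirit of Dwork's Boyarsky principle \cite{dwork}. The next lemma uses the usual reflections of Miura opers (see \cite{MV}).

\begin{lem}\label{lemrefl}
If $\lambda\in hQ^\vee$, then \eqref{eqsys} is equivalent over $\Q[x^{\pm1}]$ to $Y'=\Lambda Y$.
\end{lem}

\begin{proof}
Let $\lambda\in\mathfrak t$ be arbitrary and $0\le j\le r$. Put $a=\alpha_j(\lambda)-1$ and $g=\exp(af_j/x)$. Since $[f_j,e_k]=0$ for $k\ne j$,
$$g(\lambda+x\Lambda)g^{-1}+\theta(g)g^{-1}=\lambda-a\alpha_j^\vee+x\Lambda+\big(a\alpha_j(\lambda)-a^2-a\big)f_j/x,$$
and the last term is zero. So the class of \eqref{eqsys} is invariant under the maps $\lambda\mapsto\lambda-(\alpha_j(\lambda)-1)\alpha_j^\vee$. In the coordinate $(\rho^\vee-\lambda)/h$, these are the reflections in the walls of the fundamental alcove. They generate the affine Weyl group, which contains all translations of $\lambda$ by $hQ^\vee$.
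\end{proof}

The Fourier transform $x\mapsto-\frac d{ds}$, $\frac d{dx}\mapsto s$ turns \eqref{eqsys} into
\begin{equation}\label{eqfour}
(s-\Lambda)Z'=-(\lambda+1)Z.
\end{equation}
Its solutions satisfy $Z^{(k)}=A_kZ$, where $A_0=1$ and $A_k=-(s-\Lambda)^{-1}(\lambda+k)A_{k-1}$. Put $q=\det(s-\Lambda)$, a monic polynomial in $\Z[s]$. Write $\lambda$ in a basis of $Q^\vee$. Then the entries of $q^kA_k$ are polynomials in $s$ and $\lambda$ with integer coefficients, of degree at most $k$ in $\lambda$. Let $\delta_k={\rm lcm}(1,\ldots,k)$.

\begin{lem}\label{lemgal}
If $d\ge1$ is an integer and $d\lambda\in hQ^\vee$, then $d^{2k}\delta_k^{N-1}q^kA_k/k!\in M_N(\Z[s])$ for all $k\ge1$.
\end{lem}

\begin{proof}
Suppose first that $\lambda\in hQ^\vee$. The system \eqref{eqsys} defines a holonomic module over $W=\Qbar[x,\frac d{dx}]$. By Lemma~\ref{lemrefl}, its composition factors are of the form $W/W(\frac d{dx}-c)$ or $W/Wx$. After Fourier transform and extension to $\Qbar(s)$, the former vanish and the latter become trivial of rank one. So \eqref{eqfour} is an iterated extension of trivial systems, and it is solved by iterated integrals of rational functions. For every prime $p$, its solutions therefore converge in the open generic $p$-adic unit disc. Under this condition, the Dwork--Robba theorem (\cite{DR}, \cite[Chapter IV, \S3]{DGS}) states that the Gauss norms satisfy
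$$|A_k/k!|_p\le|\delta_k|_p^{1-N}\max_{0\le l<N}|A_l|_p.$$
The maximum equals $1$. Hence $\delta_k^{N-1}q^kA_k/k!\in M_N(\Z_p[s])$.

This matrix is polynomial in $\lambda$. By continuity, the same conclusion holds for all $\lambda\in\Z_p\otimes hQ^\vee$. This proves the lemma at the primes $p\nmid d$. If $p\mid d$, both $d^kq^kA_k$ and $d^k/k!$ are $p$-integral.
\end{proof}

Now let $\lambda$ be generic. A column of $F_\lambda x^\lambda$ has the form $x^\mu\sum u_kx^k$, where $\mu$ is zero or a non-integral rational, and $(k+\mu-\lambda)u_k=\Lambda u_{k-1}$ with $u_{-1}=0$. This recurrence shows that
$$\sum_{k\ge0}(\mu+1)_k\,u_k\,s^{-k-\mu-1},\qquad (\mu+1)_k=(\mu+1)\cdots(\mu+k),$$
is a formal solution of \eqref{eqfour}. Lemma~\ref{lemgal} says that \eqref{eqfour} satisfies Galochkin's condition. For such a system, the power series with algebraic coefficients that occur in local solutions at any point of $\mathbb P^1(\Qbar)$ are $G$-functions (\cite[Chapter V, \S6.6]{andrebook}; see also \cite[\S1]{FJ}). So the coordinates of $(\mu+1)_ku_k$ satisfy $(a)$ and $(b)$. So do the numbers $k!/(\mu+1)_k$, which are the coefficients of the $G$-function ${}_2F_1(1,1;\mu+1;x)$. Hence the coordinates of $k!\,u_k$ satisfy $(a)$ and $(b)$, and the entries of $F_\lambda$ are $E$-functions.

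\subsection{The Galois group}\label{sec43}

We may extend the constants to $\C$. Let $\Gamma\subset S$ be the Galois group attached to $Y=F_\lambda x^\lambda$, and let $T\subset S$ be the maximal torus with Lie algebra $\mathfrak t$. The matrix $\widetilde Y=x^{-\rho^\vee}Y$ satisfies
$$\theta\widetilde Y=(\lambda-\rho^\vee+e_1+\cdots+e_r+x^he_0)\widetilde Y.$$
This is a system over $\C(z)$, $z=x^h$, singular only at $0$ and $\infty$. Its Galois group $\widetilde\Gamma\subset S$ contains $\Gamma$ with finite index.

Put $\zeta=e^{2i\pi/h}$ and $\omega=\zeta^{\rho^\vee}\in T$. Then $\omega\Lambda\omega^{-1}=\zeta\Lambda$, so $F_\lambda(\zeta x)=\omega F_\lambda(x)\omega^{-1}$ by uniqueness. Thus $x^{-\rho^\vee}F_\lambda x^{\rho^\vee}$ is a single-valued function of $z$, and the monodromy of $\widetilde Y$ around $z=0$ is
$$\tau=\exp\big(2i\pi(\lambda-\rho^\vee)/h\big)\in T.$$
It generates $\widetilde\Gamma/\Gamma^0$, which is the group of a finite cover of $\C^\times$. As $\lambda$ is generic, the eigenspaces of $\tau^h=\exp(2i\pi\lambda)$ in $\mathfrak g$ are $\mathfrak t$ and the root spaces. So $\Lie\Gamma$ is the sum of a subspace of $\mathfrak t$ and of some root spaces. Consequently $T$ normalizes $\Gamma^0$, and $M=\Gamma^0T$ is a connected group containing $\widetilde\Gamma$.

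Since $\Lambda$ is semisimple, the exponential factors at infinity are the $\exp(\gamma z^{1/h})$, where $\gamma$ runs through the eigenvalues of $\Lambda$. Let $\bigoplus V_\gamma$ be the corresponding decomposition of the space of formal solutions. The group $\widetilde\Gamma$ contains the exponential torus and the formal monodromy $\sigma$ \cite[Chapter 3]{PS}. Therefore $\Lie M$ contains the non-zero semisimple element $\Lambda'$ that acts by $\gamma$ on $V_\gamma$. As $\sigma V_\gamma=V_{\zeta\gamma}$, we have $\sigma^{-1}\Lambda'\sigma=\zeta\Lambda'$.

Some basic invariant polynomial of the reductive quotient of $M$ does not vanish at $\Lambda'$, and its degree must then be a multiple of $h\ge2$. So the root system of this quotient has an irreducible component $\Delta'\subset\Delta$ with Coxeter number at least $h$. Choose a basis of $\Delta'$ made of positive roots of $\Delta$. The highest root of $\Delta'$ has height at least $h-1$ in this basis, while its height in $\Delta$ is at most $h-1$. So it is the highest root of $\Delta$, and the basis consists of simple roots of $\Delta$, necessarily all of them. Hence $\Lie\Gamma$ contains $e_j$ and $f_j$ for $1\le j\le r$, and $\Gamma=S$. Theorem~\ref{thsimple} is proved.

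\section{Proof of Theorem~\ref{th3}}\label{sec5}

\subsection{Lifting through an isogeny}

The difficulty in the next lemma lies in the denominators. A similar one arises for roots of $E$-functions in \cite[\S3.2]{zeros}, where the globally bounded case is treated.

\begin{lem}\label{lemiso}
Let $\pi:\widetilde S\to S$ be an isogeny of semisimple groups over $\Qbar$, and let $t=x^{1/n}$. Let $\tilde y\in\widetilde S(\Qbar[[t]])$ have holonomic coordinates, with $\tilde y(0)=1$. If $y=\pi(\tilde y)$ lies in $S(\calF)$, then $\tilde y$ lies in $\widetilde S(\calF)$.
\end{lem}

\begin{proof}
Embed both groups in affine spaces, and write $y=\sum c_mt^m$, $\tilde y=\sum\tilde c_mt^m$. By assumption the vectors $a_m=\lfloor m/n\rfloor!\,c_m$ satisfy $(a)$ and $(b)$. Splitting $m$ into classes modulo $n$, we see that it suffices to prove the same for $\tilde a_m=\lfloor m/n\rfloor!\,\tilde c_m$.

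Let $g_1,\ldots,g_s$ generate the ideal $I$ of $S$. Since $S$ is smooth, the map $\Qbar[X]/I^2\to\Qbar[X]/I$ has an algebra section. This gives a polynomial self-map $\nu$ of the ambient space, and polynomial identities
\begin{equation}\label{eqnewton}
\nu(X)=X+\sum_jg_j(X)A_j(X),\qquad g_j(\nu(X))=\sum_{k,l}B_{jkl}(X)g_k(X)g_l(X).
\end{equation}
Since $\pi$ is finite, each coordinate on $\widetilde S$ satisfies a monic equation whose coefficients are polynomials in the coordinates on $S$. Let $d$ bound the degrees of these polynomials and of the $g_j$, $A_j$, $B_{jkl}$. All these data, and $\tilde y$, are defined over a number field $K$.

\medskip
\emph{Archimedean places.} For each embedding $K\to\C$, the series $y$ defines an entire map to $S(\C)$ which is $O(e^{C|t|^n})$. It lifts to the covering space $\widetilde S(\C)$, so $\tilde y$ is entire. The monic equations give a bound of the same type for $\tilde y$. Cauchy's inequality on $|t|=m^{1/n}$ yields $(a)$.

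\medskip
\emph{Finite places.} At each finite place $y$ has a positive radius of convergence, and so does $\tilde y$ by the implicit function theorem. We may therefore disregard finitely many places. Let $v\mid p$ be a place such that $p\nmid\deg\pi$ and the above polynomials are $v$-integral. We work in $\C_p$, with $|p|=1/p$.

Fix $M\ge1$, let $q\le C^{M+1}$ be a common denominator of $a_0,\ldots,a_M$, and put $b=|q|^{-1}\ge1$. Let $\rho_0=p^{-1/(n(p-1))}$ if $p\le M$, and $\rho_0=1$ otherwise. Then $|c_m|\rho_0^m\le b$ for $m\le M$. Choose $\rho\in p^\Q$ with
$$\rho<\rho_0\,b^{-2d/(M+1)}.$$
Let $\mathcal T$ be the ring of power series converging on $|t|\le\rho$, with its Gauss norm.

The truncation $w_0=\sum_{m\le M}c_mt^m$ satisfies $\|w_0\|\le b$. The polynomials $g_j(w_0)$ are divisible by $t^{M+1}$ and bounded by $b^d$ on $|t|\le\rho_0$. Hence
$$\kappa:=b^d\max_j\|g_j(w_0)\|\le b^{2d}(\rho/\rho_0)^{M+1}<1.$$
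Put $w_{k+1}=\nu(w_k)$. By \eqref{eqnewton} and induction, $w_k\equiv y\bmod t^{M+1}$ and
$$\|w_k\|\le b,\qquad b^d\max_j\|g_j(w_k)\|\le\kappa^{2^k},\qquad\|w_{k+1}-w_k\|\le\kappa^{2^k}.$$
So $w_k$ tends to a point $w\in S(\mathcal T)$ with $\|w\|\le b$ and $w\equiv y\bmod t^{M+1}$.

The group $\ker\pi$ is finite abelian of order prime to $p$. The ring $\mathcal T$ is principal, and its units have roots of every order prime to $p$. By Kummer theory, every $\ker\pi$-torsor over $\mathcal T$ is trivial. So $w$ lifts to $\tilde w\in\widetilde S(\mathcal T)$, and we may take $\tilde w(0)=1$. As $\pi$ is \'etale, $\tilde w\equiv\tilde y\bmod t^{M+1}$. The monic equations give $\|\tilde w\|\le b^d$. Letting $\rho$ tend to its upper bound, we obtain
$$|\tilde c_m|\le b^{3d}\rho_0^{-m}\qquad(m\le M).$$
For $m\le M$, the quantity $|\lfloor m/n\rfloor!|\,\rho_0^{-m}$ equals $1$ if $p>M$. If $p\le M$, Legendre's formula bounds it by $p^2M\le|\delta_M|^{-4}$, where $\delta_M={\rm lcm}(1,\ldots,M)$. Thus $q^{3d}\delta_M^4\tilde a_m$ is $v$-integral for all $m\le M$. This proves $(b)$.
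\end{proof}

\subsection{End of the proof}

All groups are now taken over $\Qbar$, and we identify $\EE$ with $\varinjlim\Qbar[H_j]$ by \eqref{eqiso}. Let $U_j$ be the unipotent radical of $H_j$. Levi subgroups are conjugate, so we can choose successively Levi subgroups $M_j\subset H_j$ such that $M_{j+1}$ maps onto $M_j$. Let $Z_j$ be the connected centre of $M_j$ and $D_j$ its derived group. The transition maps are surjective on the $U_j$, $Z_j$ and $D_j$, and
\begin{equation}\label{eqlevi}
\EE\simeq\varinjlim\Qbar[U_j]\otimes\varinjlim\Qbar[M_j].
\end{equation}

\emph{Step 1: the unipotent part.} Through the exponential map, $\varinjlim\Qbar[U_j]$ is the symmetric algebra of $\varinjlim(\Lie U_j)^*$. We check that this space has infinite dimension.

The $E$-functions $\phi_k(x)=\int_0^x(e^{ku}-1)\,du/u$, $k\ge1$, are algebraically independent over $\Qbar(x,e^x)$. Otherwise, by Ostrowski's theorem, a non-trivial combination $\sum c_k\phi_k$ would lie in this field. Expanding it in powers of $e^x$ and differentiating, we would get a rational solution of $R'+kR=c_k/x$ with $c_k\ne0$. The order of the pole at $0$ rules this out.

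Given $m$, for large $j$ the field $\Qbar(t_j,e^x,\ell,\phi_1,\ldots,\phi_m)$ is a Picard--Vessiot subfield of $\Frac P_j$. Its group is an extension of $\Gm$ by a unipotent group of dimension at least $m$. Hence $\dim U_j\ge m-1$, and the first factor of \eqref{eqlevi} is $\Qbar[X_1,X_2,\ldots]$.

\medskip
\emph{Step 2: the torus.} If $\chi$ is a character of $H_j$, then $\chi(y_j)$ is a unit of $\calF$ with value $1$ at $0$. The proof of Corollary~\ref{cor}$(i)$ shows that $\chi(\eta_j)\in e^{\Qbar}$. Conversely, by Rosenlicht's theorem an invertible regular function on a connected group is a constant times a character. So each $e^\beta$ is a constant times a character, and the constant is $1$ by the Hermite--Lindemann theorem. Thus the group $\varinjlim X^*(M_j)=\varinjlim X^*(H_j)$ is $e^{\Qbar}$. In particular it is divisible.

It embeds with torsion cokernel in the torsion-free group $\varinjlim X^*(Z_j)$, so the two groups are equal. Hence $\varinjlim\Qbar[Z_j]=\EE_{\exp}$ and $\varinjlim X^*(Z_j\cap D_j)=0$. The second equality means that, for each $j$ and all large $k$, the map $Z_k\times D_k\to Z_j\times D_j$ factors through $M_k$. Therefore
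$$\varinjlim\Qbar[M_j]\simeq\EE_{\exp}\otimes\varinjlim\Qbar[D_j].$$

\emph{Step 3: simple connectedness.} Let $S_j$ be the adjoint group of $D_j$ and $\widetilde S_j$ its universal cover. The group $S_j$ is the quotient of $H_j$ by its largest normal solvable subgroup. We claim that $H_k\to S_j$ lifts to a morphism of varieties $H_k\to\widetilde S_j$ for some $k\ge j$.

Write the tautological $P_j$-point of $\Spec P_j$ as $s_jY$, with $Y\in G_j(P_j)$. Then $g(Y)=Yg$ for $g\in G_j$. So $A=\theta(Y)Y^{-1}$ is invariant under $G_j$, and lies in $\overline R_j\otimes\Lie G_j$. Setting $\ell=0$ in $Y$ gives $y_j$, by \eqref{eqfact}. Write the automorphism $\ell\mapsto\ell+c$ as $\exp(cJ)$ with $J\in\Lie G_j$. Then $Y=y_j\exp(\ell J)$, so that
\begin{equation}\label{eqlin}
\theta y_j=Ay_j-y_jJ.
\end{equation}
The connected group $G_j$ acts on $S_j$ by conjugation, through ${\rm Aut}(S_j)^0=S_j$. So $H_j\to S_j$ extends to $G_j$. Let $y$ be the image of $y_j$ in $S_j(\calF)$, and let $\tilde y\in\widetilde S_j(\Qbar[[t_j]])$ be its lift with $\tilde y(0)=1$. In a faithful representation of $\widetilde S_j$, the matrix $\tilde y$ satisfies \eqref{eqlin} with $A$ and $J$ replaced by their images under $\Lie G_j\to\Lie S_j=\Lie\widetilde S_j$. Its entries are therefore holonomic, and Lemma~\ref{lemiso} gives $\tilde y\in\widetilde S_j(\calF)$. By \eqref{eqiso}, the point $\tilde y(1)\in\widetilde S_j(\EE)$ is a morphism $H_k\to\widetilde S_j$ for some $k$. It lifts $y(1)$, which is the projection $H_k\to S_j$. This proves the claim.

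Normalize this morphism so that $1\mapsto1$. By uniqueness of lifts, the composite $\widetilde S_k\to D_k\to\widetilde S_j$ is the transition map. Hence $\varinjlim\Qbar[D_j]=\varinjlim\Qbar[\widetilde S_j]$. Each $\widetilde S_{j+1}\to\widetilde S_j$ is the projection onto a product of some of the simple factors. So this ring is a tensor product of at most countably many rings $\Qbar[S]$ with $S\in\mathcal S$.

\medskip
\emph{Step 4: every type occurs infinitely often.} Let $S$ be a simple adjoint group and $m\ge1$. With the notation of \S\ref{sec4}, choose $\lambda_0\in Q^\vee$ such that the $\alpha(\lambda_0)$, $\alpha\in\Delta\cup\{0\}$, are pairwise distinct. For distinct large primes $p_1,\ldots,p_m$, the elements $\lambda_k=\lambda_0/p_k$ are generic, and $\exp(2i\pi\lambda_k)$ has order $p_k$.

Let $\Gamma\subset S^m$ be the Galois group over $\Qbar(x)$ of the direct sum of the $m$ systems \eqref{eqsys}. It maps onto each factor by Theorem~\ref{thsimple}. If $\Gamma\ne S^m$, Goursat's lemma shows that its image in some pair of factors is the graph of an automorphism of $S$. This is impossible, because the components of the monodromy have distinct orders. So $\Gamma=S^m$.

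By Theorem~\ref{thsimple} again, the solutions of these systems lie in $P_j$ for large $j$. Since $S^m$ is connected, $G_j$ maps onto $S^m$. So does $H_j$, because $G_j/H_j$ is abelian. Thus $\widetilde S_j$ has at least $m$ simple factors of the type of $S$. Together with \eqref{eqlevi} and Steps 1--3, this proves Theorem~\ref{th3}.\qed

\section{Open questions}\label{sec6}

Can $\Psi$ be chosen with values in the ring of $E$-functions, without fractional powers of $x$? We have not been able to decide this. It is possible on the algebra generated by the values of finitely many $E$-functions whose operators in Theorem~\ref{thAB}$(i)$ have integer exponents at $0$: start the construction of \S\ref{sec2} with these operators and $n_1=1$. In general we use fractional powers to remove the semisimple part of the monodromy at $0$. We cannot exclude that it acts on some $S_j$ by an outer automorphism.

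\bigskip

By \eqref{eqiso}, $\EE_\Q$ is the coordinate ring of a limit of groups over $\Q$. Theorem~\ref{th3} describes this ring only after extension to $\Qbar$. Which $\Q$-forms of the simple groups occur?

\bigskip

Finally, parts $(ii)$ and $(iii)$ of Corollary~\ref{cor} depend on an algebraic relation between a number and its complex conjugate that defines a curve other than a line. They say nothing about real numbers such as $\pi$, $\log2$ or $2^{\sqrt2}$, which are also expected to lie outside $\EE$.

\end{document}
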